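\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amscd}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem*{Convs}{Conventions}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\Imb}{Imb}
\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title[Configuration space integrals and spaces of knots]
{Configuration space integrals and the full cohomology of spaces of knots}
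\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Configuration space integrals are shown to give a quasi-isomorphism from the graph complex to the de~Rham complex of the space of long knots, or of long links, in $\R^n$ for every $n>3$. The same holds for closed knots and links once a point is marked on each circle. For the unmarked complex of Cattaneo, Cotta-Ramusino and Longoni, integration identifies the whole graph cohomology with the circle-equivariant cohomology of the space of knots, up to the powers of the Euler class. We deduce the exact kernel and image of integration in ordinary cohomology. It is injective in graph degrees $0$ and $1$, and fails to be injective in degree $2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines which real cohomology classes of the space $\Imb(S^1,\R^n)$, $n>3$, and of the related spaces of long knots and of links, are given by configuration space integrals, and which graph cocycles give the zero class. We state the results first and then explain their background.

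\subsection{Main results}

Cattaneo, Cotta-Ramusino and Longoni \cite{CCL} introduced a complex $\D=\bigoplus\D^{k,m}$ of graphs on a circle, depending on the parity of $n$. It is bigraded by the order $k\ge1$ and the degree $m\ge0$, and the graphs with $m=0$ are the trivalent ones. Their main theorem says that integration is a chain map
\[
I\colon \D^{k,m}\to\Omega^{(n-3)k+m}(\Imb(S^1,\R^n))
\]
which is injective in cohomology for $m=0$.

More generally, let $M$ be a finite disjoint union of oriented circles and lines, and let $\Imb(M,\R^n)$ be the space of imbeddings with fixed linear ends. For a finite set $P\subset M$ of marked points there is a complex $\D(M,P)$ of graphs on $M$, in which the points of $P$ are vertices that are not integrated over. In subsection~\ref{ss:proof1} we prove:

\begin{Thm}\label{thm:1}
Let $n>3$, and suppose that $P$ meets every circle of $M$. Then
\[
I\colon\D(M,P)\to\Omega^*(\Imb(M,\R^n))
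\]
is a quasi-isomorphism. In particular, with $P=\emptyset$, the usual integration map for long knots and long links is a quasi-isomorphism.
\end{Thm}

The forms coming from the original complex $\D$ are basic for the action of $S^1$ by rotation of the parameter. This action is free, and its equivariant cohomology is the cohomology of the space $\Imb(S^1,\R^n)/\Diff^+(S^1)$ of unparametrized oriented knots. Let $u\in H^2_{S^1}(\Imb(S^1,\R^n))$ be the Euler class of the action. In subsection~\ref{ss:proof2} we prove the following, together with its extension to links.

\begin{Thm}\label{thm:2}
For every $n>3$, integration gives an isomorphism
\[
\R[u]\ \oplus\bigoplus_{k\ge1,\ m\ge0}H^{k,m}(\D)\ \xrightarrow{\ \cong\ }\ H^*_{S^1}(\Imb(S^1,\R^n)).
\]
The image of $H(\D)$ is the ideal of classes annihilated by a power of $u$.
\end{Thm}

Thus, equivariantly, the injectivity theorem of \cite{CCL} holds for all $m$. In ordinary cohomology the answer involves a combinatorial operator $S\colon H^{k,m}(\D)\to H^{k,m+2}(\D)$, defined in Section~\ref{sec:ordinary}. Write $H^t(\D)$ for the sum of the groups $H^{k,m}(\D)$ with $(n-3)k+m=t$.

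\begin{Thm}\label{thm:3}
For every $n>3$ there is an exact sequence
\[
H^{t-2}(\D)\xrightarrow{S}H^t(\D)\xrightarrow{I}
\widetilde H^t(\Imb(S^1,\R^n))\to H^{t-1}(\D)\xrightarrow{S}H^{t+1}(\D).
\]
The image of $I$ consists of the classes of positive degree pulled back from the space of unparametrized knots. The map $I$ is injective on $\bigoplus_k\bigl(H^{k,0}(\D)\oplus H^{k,1}(\D)\bigr)$, and it is not injective on $H^{2,2}(\D)$.
\end{Thm}

The example behind the last assertion also settles a question of \cite[Section 8]{CCL} about classes restricted from the space of immersions; see Corollary~\ref{cor:imm}.

\subsection{The setting}

The integrals considered here go back to Bott and Taubes \cite{BT} and to Kontsevich \cite{K1}. The construction of \cite{CCL}, with its injectivity for $m=0$, was extended to long links by Koytcheff, Munson and Voli\'c \cite{KMV}. For $m>0$, particular cocycles were shown to give nonzero classes in \cite{CCL} and by Longoni \cite{Lo} and Sakai \cite{Sa}.

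The cohomology groups themselves have been computed by homotopy theory. Lambrechts, Turchin and Voli\'c \cite{LTV} used embedding calculus and the formality of the little disks operad to prove that Vassiliev's spectral sequence for long knots collapses rationally for $n>3$. See \cite{ST} for string links and \cite{TW} for spherical knots modulo immersions. So for long knots the source and target of $I$ were known to have isomorphic cohomology, but these arguments do not show that $I$ induces an isomorphism. That statement is recorded as an open conjecture in the introduction of \cite{ST}, and its surjectivity part in that of \cite{Ko}. Theorem~\ref{thm:1} proves it. The closest result we know is due to Komendarczyk, Koytcheff and Voli\'c \cite{KKV}, who obtained a quasi-isomorphism for spaces of pure braids by combining Kontsevich's integrals with Chen's theorem on loop spaces.

Our proof is local on the knot. Marked points make $I$ natural with respect to the deletion of arcs from $M$. Once every component has been cut open, the space of imbeddings has the homotopy type of a configuration space with tangent directions, and $I$ reduces to Kontsevich's graph model of that space \cite{K2,LV}. We then delete all possible subsets of a set of $N$ arcs. For graphs and for forms alike, the resulting cube recovers the original complex in a range of degrees that grows like $(n-3)N/2$.

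Several ingredients are borrowed. The cube of punctured knots is Goodwillie's, and estimates of this kind belong to embedding calculus \cite{GKW,We}. We prove the one we need directly, by a dimension count on spaces of polynomial curves in the spirit of Vassiliev \cite{V1}. The removal of the marked point adapts Connes' exact sequence in cyclic homology \cite{Lod}, whose relation to circle actions is due to Jones \cite{J}. The vanishing arguments for boundary faces are those of \cite{K1,BT,CCL}. What is new is the localization of $I$ along the knot, which allows the two cubes to be compared by the integration map itself. We do not use \cite{LTV}, and we make no claim for $n=3$.

\subsection{Plan of the paper}

Section~\ref{sec:graphs} defines graphs with marked points and shows that their cohomology is invariant under subdivision. Section~\ref{sec:integrals} defines the integrals and treats knots that have been cut open. Section~\ref{sec:cube} contains the estimate for the cube and the proof of Theorem~\ref{thm:1}. Theorems~\ref{thm:2} and~\ref{thm:3} are proved in Sections~\ref{sec:equiv} and~\ref{sec:ordinary}. The Appendix checks Stokes' formula in the presence of marked points.

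\begin{Convs}
Always $n>3$, and coefficients are real. We fix any top form $v$ on $S^{n-1}$ which has integral $1$ and is multiplied by $(-1)^n$ under the antipodal map. Forms on spaces of maps are understood through their pullbacks to smooth finite-dimensional families, as in \cite[Section 2.2]{KMV}. Our spaces are Fr\'echet manifolds with smooth partitions of unity, so the de~Rham theorem holds for them \cite[Sections 16 and 34]{KM}. In fiber integrals the fiber variables come first. Hence, for a closed form $\omega$,
\begin{equation}\label{eq:stokes}
d\int_F\omega=(-1)^{\dim F+1}\int_{\partial F}\omega .
\end{equation}
\end{Convs}

\section{Graph complexes with marked points}\label{sec:graphs}

\subsection{Graphs on a finite set}

Let $V$ be a finite set of \emph{external} vertices. Consider finite graphs whose remaining vertices, called \emph{internal}, are at least trivalent and are connected to $V$ by paths. Multiple edges are excluded. An external vertex may carry one small loop, which counts as an edge, and an internal vertex carries none. A vertex with no edges is \emph{isolated}.

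We decorate a graph by ordering its internal vertices, ordering its edges, and directing the edges that are not loops. Let $\G(V)$ be the vector space spanned by isomorphism classes of decorated graphs, with the following relations. Exchanging two internal vertices or reversing an edge gives the sign $(-1)^n$, and exchanging two edges gives the sign $(-1)^{n-1}$. We write graphs as monomials in the edges $\theta_{ij}$, directed from $i$ to $j$, and the loops $\ell_i$. An operation that creates a multiple edge, or two loops at one vertex, has result zero.

The differential $\delta_0$ is the signed sum of the contractions of all edges with an internal endpoint. If there are $s$ internal vertices, contracting the first edge, directed towards the first internal vertex, has sign $(-1)^{ns}$ and removes that vertex. The relations determine the other signs.

Let $\Conf_V(\R^n)$ be the space of injections $V\to\R^n$. We quote the following result.

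\begin{Thm}[Kontsevich \cite{K2}; Lambrechts--Voli\'c {\cite[Chapter 8]{LV}}]\label{thm:K}
The cohomology of $(\G(V),\delta_0)$ is spanned by graphs without internal vertices. There is an isomorphism
\[
H(\G(V))\cong H^*\bigl(\Conf_V(\R^n)\times(S^{n-1})^V\bigr)
\]
which, on such graphs, replaces $\theta_{ij}$ by the pullback of $[v]$ under $(x_j-x_i)/|x_j-x_i|$, and $\ell_i$ by $[v]$ on the $i$th sphere.
\end{Thm}

The cited statement concerns graphs without loops and $\Conf_V(\R^n)$. Allowing loops tensors both sides with $H^*((S^{n-1})^V)$.

For distinct $i,j\in V$, let $\mu_{ij}$ merge $i$ with $j$, turning an edge $\theta_{ij}$, if present, into the loop at the new vertex.

\begin{Lem}\label{lem:merge}
The map $\mu_{ij}$ commutes with $\delta_0$. Mergings of disjoint pairs commute, and the two ways of merging an ordered triple by successive mergings of neighbors agree.
\end{Lem}

\begin{proof}
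A multiple edge or double loop remains a multiple edge or double loop after a merging. So an iterated merging depends only on the final quotient graph and on the order of the merged vertices. This gives the second sentence.

If no internal vertex is adjacent to both $i$ and $j$, then $\delta_0\mu_{ij}\Gamma$ and $\mu_{ij}\delta_0\Gamma$ agree term by term. Otherwise write $\Gamma=\pm\theta_{ix}\theta_{jx}\cdots$ with $x$ internal. Then $\mu_{ij}\Gamma=0$. In $\mu_{ij}\delta_0\Gamma$ only the contractions of these two edges can survive. Up to a common sign they leave the factors $\theta_{ji}$ and $(-1)^{n-1}\theta_{ij}=-\theta_{ji}$, and the remaining factors become equal after merging. So the two terms cancel.
\end{proof}

\subsection{Graphs on a one-manifold}

Let $Y$ be a finite disjoint union of points, oriented circles, and oriented intervals, which may be open, half-open or closed. Let $P\subset Y$ be a finite set of \emph{marked} points containing all boundary points and all one-point components. An \emph{arc} is a component of $Y\setminus P$ that is not a circle.

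\begin{Def}
The space $\D(Y,P)$ is spanned by pairs $(\Delta,\Gamma)$. Here $\Delta$ is an oriented component of the space of injections $T\to Y\setminus P$, for a finite set $T$ of \emph{moving} vertices, and $\Gamma\in\G(P\sqcup T)$ has no isolated moving vertex. The pair is linear in $\Gamma$, is unchanged by relabelling $T$, and changes sign with the orientation of $\Delta$.
\end{Def}

A \emph{facet} $\Delta'$ of $\Delta$ arises when an external vertex $i$ collides with the next one $j\neq i$ along $Y$, the two not being both marked. We give $\Delta'$ the boundary orientation and write $\mu_{\Delta'}=\mu_{ij}$. With $q=|T|$, set
\begin{equation}\label{eq:delta}
\delta(\Delta,\Gamma)=(-1)^q\Bigl((\Delta,\delta_0\Gamma)-\sum_{\Delta'}(\Delta',\mu_{\Delta'}\Gamma)\Bigr).
\end{equation}
Every corner of codimension two occurs twice, with opposite orientations. Together with Lemma~\ref{lem:merge}, this gives $\delta^2=0$.

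Suppose that an arc carries $r\ge1$ moving vertices, and list them first, in their natural order, in the orientation of $\Delta$. The contribution of this arc to $\delta$ is then $(-1)^qb$, where
\begin{equation}\label{eq:b}
b=\sum_{j=0}^r(-1)^jd_j .
\end{equation}
Here $d_j$ merges the $j$th vertex with the next one, and the endpoints have numbers $0$ and $r+1$. At an open end of $Y$ the corresponding $d_j$ is zero.

For a graph with $e$ edges and $s$ internal vertices put
\[
k=e-s,\qquad m=2e-3s-q=2k-s-q\ge0 .
\]
The differential preserves $k$ and raises $m$ by one. The \emph{total degree} is
\begin{equation}\label{eq:degree}
(n-1)e-ns-q=(n-3)k+m\ \ge\ (n-3)q/2 .
\end{equation}
Since $s+q\le2k$, the part of each order $k$ is finite-dimensional.

\begin{Rem}
We have $\D(S^1,\emptyset)=\R\oplus\D$, where $\R$ is spanned by the empty graph and $\D$ is the complex $\D_o$ or $\D_e$ of \cite{CCL}. The decorations are the same, with small loops in the odd case decorated in agreement with the circle. Both differentials are the ones dictated by Stokes' theorem, and a change of orientation conventions only changes generators by signs. Two loops at one vertex count as a multiple edge, in accordance with the relation $\theta_{ii}^2=0$ and with Section~8 of \cite{CCL}. For a union of lines with $P=\emptyset$ we get the complex of link diagrams of \cite{KMV,Ko}.
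\end{Rem}

\subsection{Contraction and subdivision}

Let $a$ be an arc with a marked endpoint $p$. We define a pair $(Y_a,P_a)$ and a map $\kappa\colon\D(Y,P)\to\D(Y_a,P_a)$ in two cases. In both, $\kappa$ kills every graph with a moving vertex on $a$.
\begin{enumerate}
\item If the other endpoint is a marked point $p'\ne p$, collapse the closure $\bar a$ to a marked point. On the remaining graphs $\kappa$ merges $p$ and $p'$, in their order along $a$.
\item If the other end is an open end of $Y$, delete $\bar a=a\cup\{p\}$. On the remaining graphs $\kappa$ deletes $p$ if it is isolated, and is zero otherwise.
\end{enumerate}

\begin{Lem}\label{lem:contract}
The map $\kappa$ is a quasi-isomorphism.
\end{Lem}

\begin{proof}
In case (1) it is a chain map by Lemma~\ref{lem:merge}, which also gives $\kappa(d_0-d_1)=0$ when $a$ carries one moving vertex. In case (2) it is the quotient by a subcomplex.

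Fix the order, and filter by the number of internal vertices plus the number of moving vertices outside $a$. This filtration is finite. On the associated graded source only the differential \eqref{eq:b} of $a$ remains, and on the target no differential remains. Let $L_r$ be spanned by the graphs with $r$ moving vertices on $a$, and put $L_{-1}=\D(Y_a,P_a)$ and $b|_{L_0}=\kappa$. We must show that $(L_*,b)$ is acyclic.

Assume that $p$ is the initial point of $a$; the other case is symmetric. Define $h\colon L_r\to L_{r+1}$ as follows. For $r\ge0$, it is zero if $p$ is isolated, and otherwise it transfers all edges at $p$ to a new first moving vertex on $a$. For $r=-1$ it restores $p$ as an isolated vertex; in case (1) the edges at the collapsed point are given to $p'$. Then $\kappa h=\mathrm{id}$ on $L_{-1}$.

Let $\Gamma\in L_r$ with $r\ge0$, and read $d_0=\kappa$ on $L_0$. If $p$ is not isolated, then $d_0h\Gamma=\Gamma$ and $d_{j+1}h\Gamma=hd_j\Gamma$ for $0\le j\le r$. If $p$ is isolated, then $h\Gamma=0$, $hd_0\Gamma=\Gamma$, and $hd_j\Gamma=0$ for $j>0$. In either case $(bh+hb)\Gamma=\Gamma$.
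\end{proof}

For $p\in Y\setminus P$ define the \emph{subdivision}
\[
\sigma\colon\D(Y,P)\to\D(Y,P\cup\{p\}).
\]
It adds $p$ as an isolated vertex, cuts $\Delta$ along the hypersurfaces where a moving vertex equals $p$, and sums over the pieces. The new facets cancel in pairs, so $\sigma$ is a chain map.

\begin{Cor}\label{cor:sub}
\textup{(i)} If $p$ lies on an arc, then $\sigma$ is a quasi-isomorphism.

\textup{(ii)} Suppose that every component of $Y$ is a point, a compact interval or a half-line. Let $Q\subset P$ consist of one point in each compact component. Then the inclusion $\G(Q)\to\D(Y,P)$, which adds $P\setminus Q$ as isolated vertices, is a quasi-isomorphism.
\end{Cor}

\begin{proof}
For (i), apply $\kappa$ to one of the two new arcs. The resulting pair is isomorphic to $(Y,P)$, and $\kappa\sigma=\mathrm{id}$. For (ii), apply $\kappa$ successively to all arcs with two endpoints, and then to the remaining arcs. The composite is a left inverse of the inclusion.
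\end{proof}

\section{Integrals on spaces of partial imbeddings}\label{sec:integrals}

\subsection{The integration map}

Let $M$ be a finite disjoint union of circles $\R/\mathbb Z$ and lines $\R$. Let $M_\infty$ be the union of the subsets $\{|t|\ge1\}$ of the lines. Assign to the ends of $M$ nonzero vectors of $\R^n$ with pairwise distinct directions. Let $\F$ be the affine space of smooth maps $f\colon M\to\R^n$ which on each half-line of $M_\infty$ equal $|t|$ times the assigned vector. A single line with opposite vectors gives the usual long knots.

A pair $(Y,P)$ is \emph{admissible} if $P\subset M$ is finite, $Y$ is the union of $P$ and some components of $M\setminus P$, and $Y\supset M_\infty$. Put
\[
X(Y)=\{f\in\F:\ f|_Y\text{ is injective, and } f'(t)\neq0\text{ for all }t\in Y\}.
\]
Thus $X(M)=\Imb(M,\R^n)$. Since $Y$ is the union of $M_\infty$ and a compact set, the conditions defining $X(Y)$ are open in the $C^1$ topology, and each $f\in X(Y)$ imbeds a neighborhood of $Y$.

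Let $(\Delta,\Gamma)$ be a generator of $\D(Y,P)$, and let $f\in X(Y)$. Place the internal vertices at points $x_1,\dots,x_s\in\R^n$, and each external vertex at the image under $f$ of its position in $Y$. Let $F_f\subset(\R^n)^s\times\Delta$ be the open set where all these points are distinct, with the product orientation. Each edge determines a unit vector: the direction from its source to its target, or $f'(t)/|f'(t)|$ for a loop at $t$. Let $\omega_\Gamma$ be the ordered product of the corresponding pullbacks of $v$, and set
\[
I(\Delta,\Gamma)=\int_{F_f}\omega_\Gamma .
\]

\begin{Prop}\label{prop:chain}
These integrals converge and define a chain map $I\colon\D(Y,P)\to\Omega^*(X(Y))$, which takes total degree to form degree.
\end{Prop}

The proof is in the Appendix. Two properties follow directly from the definition. First, $I\sigma=I$, because subdivision only removes sets of measure zero from the fibers. Second, for admissible pairs $(Y',P)$ and $(Y,P)$ with $Y'\subset Y$, the square
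\begin{equation}\label{eq:natural}
\begin{CD}
\D(Y',P)@>I>>\Omega^*(X(Y'))\\
@VVV @VVV\\
\D(Y,P)@>I>>\Omega^*(X(Y))
\end{CD}
\end{equation}
commutes. Its vertical maps are the inclusion of graphs and the restriction of forms.

\subsection{Knots that have been cut open}

\begin{Prop}\label{prop:base}
If $(Y,P)$ is admissible and $Y$ contains no whole component of $M$, then $I\colon\D(Y,P)\to\Omega^*(X(Y))$ is a quasi-isomorphism.
\end{Prop}

\begin{proof}
Choose $Q$ as in Corollary~\ref{cor:sub}(ii). We claim that recording positions and unit tangents gives a weak equivalence
\[
\mathrm{ev}\colon X(Y)\to\Conf_Q(\R^n)\times(S^{n-1})^Q .
\]

Let $Y'=M_\infty\cup Q$. Choose a vector field on $M$ which vanishes on $Y'$, and which on $Y\setminus Y'$ is nonzero and points along $Y$ towards $Y'$. Let $g_\lambda$, $\lambda\ge0$, be its flow. Precomposition with $g_\lambda$ preserves both $X(Y)$ and $X(Y')$. The open sets $X(g_\lambda Y)$ increase with $\lambda$ and exhaust $X(Y')$. Hence the flow carries any compact subset of $X(Y')$ into $X(Y)$, and $X(Y)\subset X(Y')$ is a weak equivalence.

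Taking $1$-jets at $Q$ is a split affine surjection on $\F$. The space $X(Y')$ is the full preimage of
\[
\Conf_Q\bigl(\R^n\setminus f(M_\infty)\bigr)\times(\R^n\setminus0)^Q,
\]
so it is homotopy equivalent to this product. Finally, $\R^n\setminus f(M_\infty)$ is a fixed star-shaped neighborhood of the origin. Shrinking configurations shows that its configuration space is weakly equivalent to $\Conf_Q(\R^n)$. This proves the claim.

By Corollary~\ref{cor:sub}(ii) we may replace $\D(Y,P)$ by $\G(Q)$. On graphs without internal vertices, which span the cohomology, $I$ is the isomorphism of Theorem~\ref{thm:K} followed by $\mathrm{ev}^*$.
\end{proof}

\section{The cube of punctured knots}\label{sec:cube}

Let $(Y,P)$ be admissible, and let $C$ be a set of $N\ge1$ arcs of $Y$ disjoint from $M_\infty$. For $B\subset C$, let $Y_B$ be obtained from $Y$ by deleting the open arcs in $C\setminus B$. All marked points are kept, so $(Y_B,P)$ is admissible. By \eqref{eq:natural}, integration is a map of cubes of complexes
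\[
\D(Y_B,P)\to\Omega^*(X(Y_B)),\qquad B\subset C .
\]
For a cube $B\mapsto K_B$ we write $\Tot K_B$ for its total complex, in which $K_B^i$ has degree $i-|C\setminus B|$. It contains $K_C$ as a subcomplex.

\subsection{Two vanishing ranges}

\begin{Lem}\label{lem:graphcube}
$H^t(\Tot\D(Y_B,P))=0$ for $t<(n-3)N/2$.
\end{Lem}

\begin{proof}
Take cohomology first in the direction of the cube. A graph whose moving vertices occupy exactly the subset $B_0$ of $C$ contributes one generator for each $B\supset B_0$. This contribution is acyclic unless $B_0=C$. In that case $q\ge N$, and \eqref{eq:degree} applies.
\end{proof}

\begin{Prop}\label{prop:formcube}
$H^t(\Tot\Omega^*(X(Y_B)))=0$ for $t<(n-3)N/2$.
\end{Prop}

\begin{proof}
\emph{Step 1: reduction to finite dimensions.} Let $\F^1$ be the space of $C^1$ maps with the prescribed ends. Let $W_d\subset\F^1$ consist of the maps that are trigonometric polynomials of degree at most $d$ on the circles, and polynomials of degree at most $d$ on the intervals $[-1,1]$. Both $\F$ and $\bigcup_dW_d$ are dense affine subspaces of $\F^1$. For every open $O\subset\F^1$, the inclusions therefore induce isomorphisms
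\[
H_*(O\cap\F)\cong H_*(O)\cong\varinjlim_d H_*(O\cap W_d).
\]
Indeed, a straight-line homotopy inside $O$ replaces any compact polyhedral family by a piecewise affine one with vertices in the dense subspace, and this also works for pairs; see \cite{Pa}.

Let $O_B\subset W_d$ be the open set defined by the same conditions as $X(Y_B)$. Apply the isomorphisms above to the cubes of singular chains and dualize. By the de~Rham theorem, it suffices to prove the vanishing for $\Tot\Omega^*(O_B)$ for all large $d$. We take $d$ so large that maps in $W_d$ realize arbitrary $1$-jets at any $2N$ distinct points of $M\setminus M_\infty$. Put $w=\dim W_d$.

\emph{Step 2: a complex of sheaves.} Let $\R_{O_B}$ be the constant sheaf on $O_B$, extended by zero to $O_\emptyset$. The alternating sums of the inclusions make
\[
\K^j=\bigoplus_{|C\setminus B|=j}\R_{O_B}
\]
a complex of sheaves on $O_\emptyset$. Its hypercohomology with compact supports is computed by the compactly supported forms on the sets $O_B$. Poincar\'e duality for these oriented $w$-manifolds gives
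\begin{equation}\label{eq:duality}
H^t(\Tot\Omega^*(O_B))\cong\mathbb H_c^{\,w-t}(O_\emptyset;\K)^* .
\end{equation}

\emph{Step 3: the stalks.} Fix $f\in O_\emptyset$. Call $a\in C$ \emph{bad} if $f\notin O_{\{a\}}$. This means that, for some $y\in a$,
\begin{equation}\label{eq:bad}
f'(y)=0,\quad\text{or}\quad f(y)=f(z)\ \text{ for some } z\in(a\cup Y_\emptyset)\setminus\{y\}.
\end{equation}
Form a graph $G_f$ with vertex set $C$ by joining two distinct arcs when their images meet. Then $f\in O_B$ if and only if $B$ contains no bad arc and no two adjacent arcs. These sets $B$ form a simplicial complex. The stalk $\K_f$ is its augmented chain complex, with $B$ in degree $N-|B|$. It is a tensor product over the components of $G_f$.

Call a component \emph{good} if it has no bad vertex. Let $g$ be the number of good components, and put $\rho(f)=N-g$. The simplicial complex of a good component has a vertex, so its augmented homology vanishes at the empty simplex. By the K\"unneth formula, $H^j(\K_f)=0$ for $j>\rho(f)$. Moreover, if $\rho(f)<N/2$ then $g>N/2$, so some good component is a single vertex. Its factor is acyclic, and hence so is $\K_f$. Therefore
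\begin{equation}\label{eq:support}
H^j(\K_f)\neq0\quad\Longrightarrow\quad\rho(f)\ge\max(j,N/2).
\end{equation}

\emph{Step 4: a dimension count.} We claim that $\{f:\rho(f)=r\}$ is contained in a semialgebraic set of dimension at most $w-(n-2)r$.

Choose a rooted spanning tree in each component of $G_f$, taking a bad root whenever possible. To each arc $a$ that is not a root, attach an equation $f(y)=f(z)$ satisfied by $f$, with $y\in a$ and $z$ in the parent of $a$. To each bad root attach an equation \eqref{eq:bad}. This gives $r$ equations with values in $\R^n$, involving at most $2r$ points.

For any fixed positions of the points in their prescribed sets, this affine system on $W_d$ has rank $nr$. To see this, recall that the jets at distinct points outside $M_\infty$ are independent variables, while the points of $M_\infty$ contribute constants. Order the arcs so that parents precede children. In a nontrivial relation among the linear parts of the equations, let $a$ be the last arc whose equation occurs. That equation depends nontrivially on the jets at points of $a$, and no earlier equation involves those jets. This is a contradiction.

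The positions of the points range over a semialgebraic set of dimension at most $2r$, each circle being regarded as the unit circle in $\R^2$. So the set of pairs consisting of positions and a solution $f$ is semialgebraic of dimension at most $2r+w-nr$. The same bound holds for its projection to $W_d$. There are finitely many choices of forests and of types of equations, and the claim follows.

\emph{Step 5: conclusion.} Put $\nu=\max(j,N/2)$. By \eqref{eq:support} and Step~4, the cohomology sheaf $\mathcal H^j(\K)$ is supported on a closed semialgebraic subset of $O_\emptyset$ of dimension at most $w-(n-2)\nu$. Here we use that closure does not increase semialgebraic dimension. On such a set, the compactly supported cohomology of any sheaf vanishes above the dimension. Thus $H^i_c(O_\emptyset;\mathcal H^j(\K))\ne0$ implies
\[
i+j\le w-(n-2)\nu+\nu\le w-(n-3)N/2 .
\]
The hypercohomology spectral sequence and \eqref{eq:duality} finish the proof.
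\end{proof}

\subsection{Proof of Theorem~\ref{thm:1}}\label{ss:proof1}

We show that the mapping cone $Z(Y,P)$ of $I$ is acyclic for every admissible pair in which $P$ meets each circle contained in $Y$. We use induction on the number of components of $M$ contained in $Y$. If there are none, this is Proposition~\ref{prop:base}.

Otherwise choose such a component $L$. By Corollary~\ref{cor:sub}(i) and the identity $I\sigma=I$, adding marked points in $Y$ does not change the cohomology of $Z(Y,P)$. So, given any $N$, we may assume that $L$ contains a set $C$ of $N$ arcs disjoint from $M_\infty$.

For $B\ne C$, the set $Y_B$ does not contain $L$, and $Z(Y_B,P)$ is acyclic by induction. Hence $Z(Y,P)\to\Tot Z(Y_B,P)$ is a quasi-isomorphism. Its target is the cone of
\[
\Tot\D(Y_B,P)\to\Tot\Omega^*(X(Y_B)).
\]
By Lemma~\ref{lem:graphcube} and Proposition~\ref{prop:formcube}, we get $H^t(Z(Y,P))=0$ whenever $t+1<(n-3)N/2$. Since $n>3$ and $N$ is arbitrary, $Z(Y,P)$ is acyclic. The theorem is the case $Y=M$. \qed

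\section{Unmarked circles and equivariant cohomology}\label{sec:equiv}

Now let $P\subset M$ be any finite set, and let $U$ be the set of circles that miss $P$. The torus $\mathbb T=(S^1)^U$ acts freely on $X=\Imb(M,\R^n)$ by rotating the parameters. The projection $X\to X/\mathbb T$ is a principal bundle, with local slices given by $L^2$-orthogonality to the orbits. The $1$-forms
\[
(\eta_c)_f(\xi)=\frac{\int_c\langle\xi,f'\rangle\,dt}{\int_c|f'|^2\,dt},\qquad c\in U,
\]
are the components of a connection. The complex $\Omega_U$ of $\mathbb T$-basic forms computes $H^*_{\mathbb T}(X)$. We fix the signs of the Euler classes by $u_c=[d\eta_c]$.

Reparametrizing an unmarked circle changes neither the configurations in $\R^n$ over which we integrate nor the unit vectors attached to the edges. So $I$ takes values in $\Omega_U$.

A graph \emph{touches} a circle if it has a non-isolated vertex there. For $J\subset U$, let $\D_J(M,P)$ be spanned by the graphs which, among the circles of $U$, touch exactly those in $J$. This is a subcomplex. Put
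\[
\widehat\D(M,P)=\bigoplus_{J\subset U}\D_J(M,P)\otimes\R[u_c:c\in U\setminus J],
\]
where the $u_c$ are closed variables of degree $2$. Extend $I$ to a chain map $\widehat I$ by $u_c\mapsto d\eta_c$.

\begin{Thm}\label{thm:links}
The map $\widehat I\colon\widehat\D(M,P)\to\Omega_U$ is a quasi-isomorphism. In particular, $I\colon H(\D(M,P))\to H^*_{\mathbb T}(X)$ is injective.
\end{Thm}

\subsection{Removing a marked point}

Fix $c\in U$ and $p\in c$, and put $P'=P\cup\{p\}$ and $U'=U\setminus\{c\}$. Separating the graphs that touch $c$ from the others gives decompositions of complexes
\[
\widehat\D(M,P)=\A\oplus\B[u_c],\qquad\widehat\D(M,P')=\A'\oplus\B .
\]
Subdivision gives a chain map $\sigma\colon\A\to\A'$.

Define $\varphi\colon\A'\to\A$, of degree $-1$, as follows. It is zero if $p$ is isolated. Otherwise it makes $p$ a moving vertex and replaces $\Delta$ by $\Delta\times S^1$, where $S^1$ rotates all the vertices on $c$ simultaneously.

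\begin{Lem}\label{lem:connes}
The map $\varphi$ is surjective and anticommutes with $\delta$. The map $\sigma\colon\A\to\ker\varphi$ is a quasi-isomorphism.
\end{Lem}

\begin{proof}
Write $\A'=\bigoplus_{r\ge1}(E_r^0\oplus E_r^1)$, where $r$ counts the non-isolated vertices on $c$, and $p$ is isolated in $E_r^0$ but not in $E_r^1$. The sum of the $E_r^1$ is a subcomplex. Merging the first moving vertex on $c$ with $p$ is an isomorphism $d_0\colon E_r^0\to E_r^1$, by which we identify the two spaces.

Let $\tau$ act on $E^0_r$ by moving the last vertex on $c$ to the first place, with the sign $(-1)^{r-1}$. It generates an action of $\mathbb Z/r$, whose coinvariants form the part of $\A$ with $r$ vertices on $c$. In these terms:
\begin{itemize}
\item $\varphi$ on $E_r^1$ is, up to sign, the projection to the coinvariants;
\item $\sigma$ is the norm $1+\tau+\dots+\tau^{r-1}$, with values in $E_r^0$;
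\item by \eqref{eq:b}, the component $E_r^0\to E_r^1$ of $\delta$ is $\pm(d_0+(-1)^rd_r)=\pm(1-\tau)$.
\end{itemize}
So $\varphi$ is surjective, and $\varphi\delta=0=\delta\varphi$ on $E^0_r$. On $E_r^1$ the identity $\varphi\delta=-\delta\varphi$ follows from \eqref{eq:delta}, since the facets of $\Delta\times S^1$ are the products $\Delta'\times S^1$.

In characteristic zero the norm identifies coinvariants with invariants. Hence $\sigma$ is injective, and
\[
\ker\varphi/\sigma\A=\bigoplus_r E_r^0/\ker(1-\tau)\ \oplus\ \bigoplus_r(1-\tau)E_r^1 .
\]
The second summand is a subcomplex, and the component of $\delta$ from the first summand to the second is bijective. So this quotient is the cone of an isomorphism, and it is acyclic.
\end{proof}

Let $\Av$ denote averaging of forms over the rotations of $c$, and let $\iota$ be contraction with the generating vector field. Then $\iota\Av$ is pullback by the action $S^1\times X\to X$, followed by integration over $S^1$. Fubini's theorem gives
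\begin{equation}\label{eq:phi}
\iota\Av\widehat I=\widehat I\varphi\qquad\text{on }\A'.
\end{equation}
When $p$ is isolated both sides are zero, because the integrand on the left has no component along the position of $p$.

\subsection{Proof of Theorems~\ref{thm:links} and~\ref{thm:2}}\label{ss:proof2}

We prove Theorem~\ref{thm:links} by induction on $|U|$. The case $U=\emptyset$ is Theorem~\ref{thm:1}. For the inductive step we keep the notation above.

Let $\mathcal W=\Lambda[y]\otimes\R[u_c]$, with $\deg y=1$ and $dy=u_c$. Its cohomology is $\R$. Let $\Omega_{U'}^{\rm inv}\subset\Omega_{U'}$ consist of the forms invariant under rotations of $c$. Consider the diagram
\[
\begin{CD}
\ker\varphi\oplus\B[u_c]@>>>\A'\oplus(\mathcal W\otimes\B)@>{\varphi\oplus\partial_y}>>(\A\oplus\B[u_c])[-1]\\
@VVV @VVV @VV{\widehat I}V\\
\Omega_U@>>>\Omega_{U'}^{\rm inv}@>{\iota}>>\Omega_U[-1].
\end{CD}
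\]
Both rows are short exact sequences of complexes. For the lower one, note that $\iota(\eta_c\wedge\omega)=\omega$ when $\omega\in\Omega_U$. The middle vertical map is $\Av\widehat I$ on $\A'$. On $\mathcal W\otimes\B$ it is given by $\widehat I$ together with $y\mapsto\eta_c$ and $u_c\mapsto d\eta_c$. The right square commutes by \eqref{eq:phi} and because $\widehat I(\B)\subset\Omega_U$. The left vertical map is the induced map on kernels.

The inclusion $\B\to\mathcal W\otimes\B$ is a quasi-isomorphism. So is $\Av\colon\Omega_{U'}\to\Omega_{U'}^{\rm inv}$, since rotations of $c$ are homotopic to the identity through maps commuting with the other rotations. By the inductive hypothesis, the middle vertical map is therefore a quasi-isomorphism.

The left vertical map, composed with $\sigma\oplus\mathrm{id}$, is $\widehat I\colon\widehat\D(M,P)\to\Omega_U$. By Lemma~\ref{lem:connes}, its cone has the same cohomology as the cone $Z$ of $\widehat I$. The long exact sequence of the three cones now gives $H^{t-1}(Z)\cong H^{t+1}(Z)$ for all $t$. Since $Z$ is bounded below, it is acyclic. This proves Theorem~\ref{thm:links}.

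Now take $M=S^1$ and $P=\emptyset$. Then $\A=\D$ and $\B=\R$, and we obtain the isomorphism of Theorem~\ref{thm:2}. To identify the image of $H(\D)$, let $x\in\D^{k,m}$ be a cocycle, and choose $x'\in\A'$ of bidegree $(k,m+1)$ with $\varphi x'=x$. Then $\delta x'$ is a cocycle of $\ker\varphi$. By Lemma~\ref{lem:connes} it determines a class
\begin{equation}\label{eq:S}
\sigma^{-1}[\delta x']\in H^{k,m+2}(\D).
\end{equation}
By \eqref{eq:phi}, the form $\Av I(x')-\eta_c\wedge I(x)$ is basic. Differentiating it shows that the image of the class \eqref{eq:S} in equivariant cohomology is $u\,[I(x)]$.

Thus multiplication by $u$ preserves the image of each order $k$ and raises $m$ by two. As $m\le2k$, every element of $I(H(\D))$ is annihilated by a power of $u$. The complementary summand $\R[u]$ is torsion-free, so $I(H(\D))$ is exactly the torsion ideal. \qed

\section{The kernel of integration in ordinary cohomology}\label{sec:ordinary}

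We keep $M=S^1$ and $X=\Imb(S^1,\R^n)$. Define $S[x]$ to be the class \eqref{eq:S}. Equivalently, under the identification $H(\ker\varphi)\cong H(\D)$, the operator $S$ is the connecting homomorphism of
\begin{equation}\label{eq:ses}
0\to\ker\varphi\to\A'\xrightarrow{\varphi}\D[-1]\to0 .
\end{equation}
It is computed by finite linear algebra in each order, and depends only on the parity of $n$.

\subsection{A nontrivial cocycle with exact integral}

Put $\epsilon=(-1)^n$. On the unmarked circle with two moving vertices, oriented by $dt_1dt_2$, consider the graphs
\[
\Gamma=\theta_{12}\ell_1,\qquad\Lambda=\ell_1\ell_2
\]
in $\D^{2,2}$. Exchanging the labels shows that $\theta_{12}\ell_2=-\epsilon\Gamma$ and $\Lambda=\epsilon\Lambda$. For odd $n$ we have $\Gamma\neq0$ and $\Lambda=0$. For even $n$ the two graphs are linearly independent.

\begin{Prop}\label{prop:example}
The graph $\Gamma$ represents a nonzero class in $H^{2,2}(\D)$, and $I(\Gamma)$ is exact on $X$.
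\end{Prop}

\begin{proof}
A graph of bidegree $(2,m)$ has $4-m$ vertices. Hence $\D^{2,3}=0$, and $\Gamma$ is a cocycle. A graph with three vertices has no internal vertex, since such a vertex needs three distinct neighbors. So $\D^{2,1}$ is spanned by $\theta_{12}\theta_{23}$ and $\theta_{12}\ell_3$. Up to a common sign, their differentials are
\begin{equation}\label{eq:small}
\ell_1\theta_{12}-\theta_{12}\ell_2=0
\quad\text{and}\quad
\ell_1\ell_2-\theta_{12}\ell_2+\theta_{12}\ell_1=\Lambda+(1+\epsilon)\Gamma .
\end{equation}
In neither parity is $\Gamma$ a coboundary.

Now mark a point, with label $0$, and number the moving vertices in order from it. Then $\sigma\Gamma=\theta_{12}\ell_1-\epsilon\,\theta_{12}\ell_2$. Put
\[
\alpha=\theta_{01}\theta_{02},\qquad\beta=\theta_{02}\theta_{12},\qquad\gamma=\theta_{01}\theta_{12}.
\]
For graphs with three moving vertices, \eqref{eq:b} gives
\begin{align*}
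b(\theta_{12}\theta_{13})&=\alpha+\epsilon\,\theta_{12}\ell_1+\gamma,\\
b(\theta_{13}\theta_{23})&=\beta+\theta_{12}\ell_2-\alpha,\\
b(\theta_{02}\theta_{13})&=2\alpha-\gamma+\beta .
\end{align*}
So $\Xi=\theta_{12}\theta_{13}-\theta_{13}\theta_{23}-3\,\theta_{02}\theta_{13}$ satisfies
\[
\delta\Xi=-b\,\Xi=-\epsilon\,\sigma\Gamma+4(\alpha+\beta-\gamma).
\]
Let $\Upsilon=\theta_{0x}\theta_{1x}\theta_{2x}$ be the tripod with internal vertex $x$. Every merging of its external vertices creates a double edge, so $\delta\Upsilon=\delta_0\Upsilon=\epsilon(\alpha+\beta-\gamma)$. Therefore $\sigma\Gamma=\delta(4\Upsilon-\epsilon\,\Xi)$, and
\[
I(\Gamma)=I(\sigma\Gamma)=d\,I(4\Upsilon-\epsilon\,\Xi).\qedhere
\]
\end{proof}

The form $I(\Gamma)$ has degree $2n-4$. Its exactness agrees with Vassiliev's computation \cite{V2}, according to which classes of order two of closed knots can occur only in degrees $2n-6$ and $2n-3$. By Theorem~\ref{thm:2}, however, $I(\Gamma)$ has no basic primitive.

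\subsection{Proof of Theorem~\ref{thm:3}}

We have $\D(S^1,\{p\})=\R\oplus\A'$, so Theorem~\ref{thm:1} identifies $H(\A')$ with $\widetilde H^*(X)$. Since $I\sigma=I$, the long exact sequence of \eqref{eq:ses} becomes the stated sequence. In particular the kernel of $I$ is the image of $S$, which lies in the degrees $m\ge2$. This gives injectivity for $m\le1$, and Proposition~\ref{prop:example} shows that injectivity fails for $m=2$. The description of the image follows from Theorem~\ref{thm:2}, because $u$ pulls back to zero on $X$. \qed

\subsection{Classes restricted from immersions}

Let $n$ be even. We recall two facts from \cite[Section 8]{CCL}. First, $H^*(\Imm(S^1,\R^n))$ is the free graded commutative algebra on two classes $\zeta$ and $\pi$. Here $\zeta$, of degree $n-1$, is the pullback of $[v]$ by the unit tangent at the base point, and $\pi$, of degree $n-2$, is the integral over the circle of the pullback of $v$ by the unit tangent. Second, $\zeta$, $\pi$ and $\zeta\pi$ restrict nontrivially to $X$. The behavior of the higher powers of $\pi$ was left open there.

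\begin{Cor}\label{cor:imm}
For even $n>3$, the kernel of $H^*(\Imm(S^1,\R^n))\to H^*(\Imb(S^1,\R^n))$ is the ideal generated by $\pi^2$.
\end{Cor}

\begin{proof}
By Fubini's theorem, $\pi^2$ restricts to $\pm[I(\Lambda)]$. By \eqref{eq:small}, $\Lambda$ is cohomologous to $-2\Gamma$, so this class is zero by Proposition~\ref{prop:example}. The remaining monomials $1,\pi,\zeta,\zeta\pi$ have distinct degrees and nonzero restrictions.
\end{proof}

\appendix
\section{Boundary faces in the presence of marked points}

We prove Proposition~\ref{prop:chain}, following the arguments of \cite{BT,K1,CCL,KMV}.

\subsection{Compactification}

Compactify the space of configurations of all vertices of $\Gamma$ in $\R^n=S^n\setminus\{\infty\}$ as in \cite{AS,BT}. The direction maps between vertices extend smoothly to this manifold with corners. Let $\overline F_f$ be the closure of $F_f$ in it.

Near a point of $f(Y)$ choose coordinates in which $f(Y)$ lies on a line. Near $\infty$ use inversion, which turns the ends into distinct half-lines from the origin. A standard chart of the compactification is indexed by a nested family of clusters. Its coordinates are a scale parameter for each cluster, the normalized relative positions within each cluster, and the positions of the outermost clusters and remaining points.

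Measure relative positions from the marked vertex or from $\infty$ if the cluster contains one, and otherwise from a moving vertex if it contains one. The conditions defining $F_f$ then fix some position coordinates and confine others to lines, in a prescribed order. They do not involve the scale parameters. Thus, as in \cite[Appendix]{BT} and \cite[Section 4]{KMV}, $\overline F_f$ is a compact manifold with corners whose codimension-one faces correspond to single clusters. No cluster contains two marked points.

A smooth family in $X(Y)$ locally consists of imbeddings of one neighborhood of $Y$. By isotopy extension it is locally induced, near $Y$, by a smooth family of compactly supported diffeomorphisms of $\R^n$. These act on the compactification and trivialize the family $\overline F_f$. The unit tangents also extend smoothly, being constant along the ends. So $I(\Delta,\Gamma)$ is a smooth form of degree \eqref{eq:degree}, and \eqref{eq:stokes} applies.

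\subsection{Principal faces}

Suppose that exactly two vertices collide. If one is internal, their relative direction ranges over $S^{n-1}$. The integral over this sphere is zero unless they are joined by an edge, and in that case it contracts the edge. If both are external, we are on a facet of $\Delta$, and the direction from the first vertex to the second becomes the unit tangent. This gives $\mu_{ij}$. Multiple edges and double loops give zero because $v\wedge v=0$.

For the signs, let the first edge point towards the first internal vertex. The corresponding sphere has the negative of its usual orientation as a boundary of $F_f$, so \eqref{eq:stokes} gives $(-1)^{ns+q}$. A facet of $\Delta$ acquires the sign $(-1)^{ns}$ in the product $(\R^n)^s\times\Delta$, so \eqref{eq:stokes} gives $(-1)^{q+1}$. These are the signs in \eqref{eq:delta}. It remains to show that no other face contributes.

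\subsection{Hidden faces}

Let a set $\Sigma$ of $r$ external and $s'$ internal vertices collapse at a finite point, with $r+s'\ge3$. The face fibers over the configuration space of the quotient graph. Its fiber consists of the configurations of $\Sigma$ modulo translations and dilations, with the external vertices on a line in the tangent direction. The fiber has dimension $ns'-n-1$ if $r=0$, and $r+ns'-2$ if $r>0$. This description is the same whether or not one of the vertices is marked.

Let $\omega'$ be the product of the forms of the $e'$ edges joining distinct vertices of $\Sigma$. All other factors, including loops, come from the base. If $r>0$, the fiber integral of $\omega'$ is the pullback, by the unit tangent, of a form on $S^{n-1}$. If $r=0$ it is a number. We show that it vanishes, counting valences with respect to these $e'$ edges.

Suppose that a vertex has valence zero, or that an internal vertex has valence one. Move that vertex alone: along the line if it is external, and along its edge if it has one. At least two other points stay fixed, so this is a nonzero tangent vector to the fiber. It lies in the kernel of $\omega'$, and the fiber integral vanishes.

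Suppose that an internal vertex $x$ has valence two, with neighbors $y$ and $z$. Integrate over $x$ first. Kontsevich's involution $x\mapsto y+z-x$ multiplies the orientation by $(-1)^n$ and the integrand by $(-1)^{n-1}$. So the integral vanishes.

In the remaining case $2e'\ge3s'+r$. If $r=0$, then $\deg\omega'\ge ns'$ exceeds the dimension of the fiber, so $\omega'=0$. If $r>0$, the form on $S^{n-1}$ has degree at least
\[
\frac{(n-1)(3s'+r)}2-(r+ns'-2)=\frac{(n-3)(r+s')}2+2>n-1,
\]
because $r+s'\ge3$ and $n>3$. Hence it is zero.

\subsection{Faces at infinity}

Let $r$ moving and $s'$ internal vertices escape to infinity. The face is a product, one factor of which is the space of their configurations in $\R^n\setminus0$ modulo dilations, with the moving vertices on the fixed half-lines. This factor has dimension $r+ns'-1$. The forms of all edges incident to the escaping vertices are pulled back from it. There are at least $(3s'+r)/2$ such edges, so their product has degree at least $(n-1)(3s'+r)/2\ge r+ns'$, and it vanishes. This completes the proof of Proposition~\ref{prop:chain}. \qed

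\begin{thebibliography}{GKW}

\bibitem[AS]{AS} S.~Axelrod, I.~M.~Singer, \emph{Chern--Simons perturbation theory II}, J. Differential Geom. 39 (1994), 173--213.

\bibitem[BT]{BT} R.~Bott, C.~Taubes, \emph{On the self-linking of knots}, J. Math. Phys. 35 (1994), 5247--5287.

\bibitem[CCL]{CCL} A.~S.~Cattaneo, P.~Cotta-Ramusino, R.~Longoni, \emph{Configuration spaces and Vassiliev classes in any dimension}, Algebr. Geom. Topol. 2 (2002), 949--1000.

\bibitem[GKW]{GKW} T.~Goodwillie, J.~Klein, M.~Weiss, \emph{Spaces of smooth embeddings, disjunction and surgery}, in: Surveys on Surgery Theory, Vol.~2, Ann. of Math. Stud. 149 (2001), 221--284.

\bibitem[J]{J} J.~D.~S.~Jones, \emph{Cyclic homology and equivariant homology}, Invent. Math. 87 (1987), 403--423.

\bibitem[KKV]{KKV} R.~Komendarczyk, R.~Koytcheff, I.~Voli\'c, \emph{Diagram complexes, formality, and configuration space integrals for spaces of braids}, arXiv:1805.09242.

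\bibitem[K1]{K1} M.~Kontsevich, \emph{Feynman diagrams and low-dimensional topology}, in: First European Congress of Mathematics, Vol.~II, Progr. Math. 120 (1994), 97--121.

\bibitem[K2]{K2} M.~Kontsevich, \emph{Operads and motives in deformation quantization}, Lett. Math. Phys. 48 (1999), 35--72.

\bibitem[Ko]{Ko} R.~Koytcheff, \emph{Bott--Taubes--Vassiliev cohomology classes by cut-and-paste topology}, arXiv:1512.06654.

\bibitem[KMV]{KMV} R.~Koytcheff, B.~Munson, I.~Voli\'c, \emph{Configuration space integrals and the cohomology of the space of homotopy string links}, J. Knot Theory Ramifications 22 (2013), 1350061.

\bibitem[KM]{KM} A.~Kriegl, P.~Michor, \emph{The Convenient Setting of Global Analysis}, Math. Surveys Monogr. 53, Amer. Math. Soc., 1997.

\bibitem[LTV]{LTV} P.~Lambrechts, V.~Turchin, I.~Voli\'c, \emph{The rational homology of spaces of long knots in codimension $>2$}, Geom. Topol. 14 (2010), 2151--2187.

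\bibitem[LV]{LV} P.~Lambrechts, I.~Voli\'c, \emph{Formality of the little $N$-disks operad}, Mem. Amer. Math. Soc. 230 (2014), no.~1079.

\bibitem[Lod]{Lod} J.-L.~Loday, \emph{Cyclic Homology}, Grundlehren Math. Wiss. 301, Springer, 1992.

\bibitem[Lo]{Lo} R.~Longoni, \emph{Nontrivial classes in $H^*(\mathrm{Imb}(S^1,\R^n))$ from nontrivalent graph cocycles}, Int. J. Geom. Methods Mod. Phys. 1 (2004), 639--650.

\bibitem[Pa]{Pa} R.~Palais, \emph{Homotopy theory of infinite dimensional manifolds}, Topology 5 (1966), 1--16.

\bibitem[Sa]{Sa} K.~Sakai, \emph{Nontrivalent graph cocycle and cohomology of the long knot space}, Algebr. Geom. Topol. 8 (2008), 1499--1522.

\bibitem[ST]{ST} P.~A.~Songhafouo Tsopm\'en\'e, V.~Turchin, \emph{Rational homology and homotopy of high dimensional string links}, arXiv:1504.00896.

\bibitem[TW]{TW} V.~Turchin, T.~Willwacher, \emph{On the homotopy type of the spaces of spherical knots in $\R^n$}, arXiv:2012.09965.

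\bibitem[V1]{V1} V.~A.~Vassiliev, \emph{Cohomology of knot spaces}, in: Theory of Singularities and its Applications, Adv. Soviet Math. 1 (1990), 23--69.

\bibitem[V2]{V2} V.~A.~Vassiliev, \emph{Topology of two-connected graphs and homology of spaces of knots}, arXiv:math/9707212.

\bibitem[We]{We} M.~Weiss, \emph{Homology of spaces of smooth embeddings}, Q. J. Math. 55 (2004), 499--504.

\end{thebibliography}

\end{document}
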